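\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\BV}{\mathfrak{BV}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dH}{\dim_{\mathrm{H}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{Le}{Lemma}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Le]{Corollary}
\newtheorem{Rem}[Le]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Undecidability of $L_1$ embedding theorems\\ and of dimension estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}
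\maketitle

\begin{abstract}
We prove that no algorithm decides whether a differential operator with constant integer coefficients is dominated in~$L_1(\R^d)$ by a given finite collection of such operators. We also prove that it is undecidable whether the least Hausdorff dimension of measures on~$\R^4$ obeying a given linear differential constraint equals two.
\end{abstract}

\section{Introduction}
Let~$Q,P_1,\ldots,P_r$ be polynomials in~$d$ variables. The Sobolev-type space generated in~$L_1$ by the operators~$P_j(\partial)$ embeds into the one generated by~$Q(\partial)$ when
\begin{equation}\label{Domination}
\|Q(\partial)u\|_{L_1}\lesssim \sum_{j=1}^r\|P_j(\partial)u\|_{L_1},\qquad u\in C_0^\infty(\R^d).
\end{equation}
If~$L_1$ is replaced with~$L_2$, Plancherel's theorem turns~\eqref{Domination} into the inequality~$|Q(i\xi)|\lesssim\sum_j|P_j(i\xi)|$, which Tarski's algorithm can check. No such reduction exists in~$L_1$. Nevertheless, the main theorems of the subject have the same form: an estimate is equivalent to an elementary condition on the symbols. The oldest example is the following.

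\begin{Th}[Ornstein \cite{Ornstein}]\label{OrnsteinTh}
Let~$Q,P_1,\ldots,P_r$ be homogeneous of the same degree. Then~\eqref{Domination} holds if and only if~$Q$ is a linear combination of the~$P_j$.
\end{Th}

See~\cite{KK} for systems and~\cite{KSW} for an anisotropic version. Another example is van Schaftingen's theorem~\cite{vS}: a homogeneous operator~$A$ of order~$k$ satisfies~$\|\nabla^{k-1}u\|_{L_{d/(d-1)}}\lesssim\|Au\|_{L_1}$ exactly when its symbol is elliptic and cancelling.

Ayoush, Stolyarov, and Wojciechowski~\cite{ASW} proposed to study such phenomena for general translation invariant spaces. They asked on which of these spaces the Hardy--Littlewood--Sobolev inequality survives at~$p=1$, and how singular the measures in them may be. They answered both questions in a martingale model, by a linear algebraic condition and by an explicit formula. They also observed that the right notion of dilation invariance is unclear and that isotropy appears to be inessential. For the Hardy--Littlewood--Sobolev inequality, Stolyarov has confirmed the predictions of the model, first for isotropic and then for anisotropic dilations~\cite{St1,St3}.

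One may therefore hope for a criterion for~\eqref{Domination}, and for a formula for the dimension, that apply to all operators with constant coefficients. We show that neither can exist in any effective form.

\begin{Th}\label{Main}
There is no algorithm that takes a natural number~$d$ and polynomials~$Q,P_1,\ldots,P_r$ in~$d$ variables with integer coefficients, and decides whether~\eqref{Domination} holds.
\end{Th}

The constant in~\eqref{Domination} is not prescribed, the function~$u$ is scalar, and there is no boundary or periodicity. The theorem excludes every criterion that is a first order statement about real numbers computed from the symbols. Ellipticity, cancellation, and rank conditions are statements of this kind.

\subsection{Dimension of measures}
Put~$D=-i\nabla$. For a collection~$R=(R_1,\ldots,R_\ell)$ of polynomials, let
\begin{equation*}
\BV(R)=\big\{\mu=(R_1(D)u,\ldots,R_\ell(D)u)\;\big|\; u\in\mathcal{S}'(\R^d),\ \mu\hbox{ is a finite measure}\big\}.
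\end{equation*}
The lower Hausdorff dimension~$\dH\mu$ is the infimum of the dimensions of Borel sets of positive~$|\mu|$-measure. The dimension problem asks for the number
\begin{equation*}
\kappa(R)=\inf\{\dH\mu\mid \mu\in\BV(R),\ \mu\ne0\}.
\end{equation*}
It equals~$d-1$ for the gradient, and it is at least~$d-1$ for the collection of pure derivatives~$\partial_j^{m_j}$ of arbitrary positive orders~\cite{SW}. Other lower bounds may be found in~\cite{RW,ADHR,St2,Ayoush}. For homogeneous operators, a conjecture from~\cite{ADHR} predicts an algebraic answer.

A \emph{tile set} is a finite set of colors with two binary relations~$\mathcal{H}$ and~$\mathcal{V}$. It \emph{tiles the plane} if~$\Z^2$ can be colored so that every pair of horizontal neighbors is in~$\mathcal{H}$ and every pair of vertical neighbors is in~$\mathcal{V}$. By Berger's theorem~\cite{Berger}, this property is undecidable.

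\begin{Th}\label{Dimension}
From a tile set one can compute a collection~$R$ of polynomials in four variables with integer coefficients such that~$\kappa(R)=2$ if the set tiles the plane, and~$\kappa(R)>2$ otherwise. In particular, no algorithm decides whether~$\kappa(R)=2$.
\end{Th}

\subsection{The discrete model}
The proof of Theorem~\ref{Main} passes through a problem on projections of finite sets, of the kind that appears in the arithmetic approach to the Kakeya problem~\cite{KT}. We write~$[N]=\{0,1,\ldots,N-1\}$.

\begin{Def}
A \emph{system} is a collection of linear maps~$\pi_0\colon\Z^k\to\Z^2$ and~$\pi_1,\ldots,\pi_r\colon\Z^k\to\Z^m$.

It is \emph{feasible} if, for some constant~$C$ and arbitrarily large~$N$, there are sets~$E\subset[N]^k$ with
\begin{equation*}
|\pi_0E|\geq N^2/C\qquad\hbox{and}\qquad|\pi_jE|\leq CN,\quad j\geq1.
\end{equation*}

It is \emph{obstructed} if there is~$\gamma\in(0,1)$ such that, for all large~$N$, every set~$E\subset[N]^k$ with~$|\pi_jE|\leq N^{1+\gamma}$ for all~$j\geq1$ satisfies~$|\pi_0E|\leq N^{2-\gamma}$.
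\end{Def}

In Section~\ref{SAlg} we show that no algorithm separates feasible systems from obstructed ones. The closest earlier results are the undecidability theorems for entropies and network codes due to Li~\cite{Li}, K\"uhne and Yashfe~\cite{KY}, and Yashfe~\cite{Yashfe}. The idea of encoding a word problem by the sizes of projections comes from these papers. We need exact solutions in one case and the absence of approximate ones in the other, so we give a separate proof.

Section~\ref{SComb} translates a system into an inequality for transport operators in~$L_1(\ell_2)$. Sections~\ref{SFourier} and~\ref{SProof} convert it into a single scalar inequality. The conversion rests on a two-sided square function estimate in~$L_1$ for functions whose spectrum lies near a circle (Lemma~\ref{Circle}). Theorem~\ref{Dimension} is proved in Section~\ref{SDim}, which can be read independently.

We abbreviate~$\|\cdot\|_{L_p}$ to~$\|\cdot\|_p$. The spectrum of a function is the support of its Fourier transform. Sections~\ref{SAlg}--\ref{SProof} involve a large parameter ($N$,~$1/\delta$, or~$\Lambda$). The notation~$X\lessapprox Y$ means that, for every~$\eps>0$, the ratio~$X/Y$ is at most a constant times the power~$\eps$ of this parameter.

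\section{Algebraic part}\label{SAlg}
Fix a deterministic Turing machine with a one-sided tape and two halting states~$q_0,q_1$. Let~$\mathcal{X}$ and~$\mathcal{Y}$ be the sets of inputs~$n\in\mathbb{N}$ on which it halts in~$q_0$ and in~$q_1$, respectively. By a classical theorem of Kleene, we may choose the machine so that no computable set contains~$\mathcal{X}$ and is disjoint from~$\mathcal{Y}$. All rings and their homomorphisms are unital.

\subsection{From machines to rings}
The next lemma is close to the theorems of Gurevich~\cite{Gurevich} and Slobodskoi~\cite{Slobodskoi}.

\begin{Le}\label{Rings}
Given~$n$, one can compute a finite presentation of a ring~$\A_n$ such that~$\A_n=0$ if~$n\in\mathcal{X}$, and~$\A_n$ has a homomorphism to a matrix ring~$M_s(\Z)$,~$s\geq1$, if~$n\in\mathcal{Y}$.
\end{Le}
\begin{proof}
Following Post, write a configuration as a word that contains one state letter, placed before the scanned cell, and ends with a marker~$\#$. The machine acts by finitely many rewriting rules of the forms~$qa\to bq'$,~$cqa\to q'cb$, and~$q\#\to q\square\#$, where~$q$ is not halting and~$\square$ is the blank. No rule shortens a word, and at most one rule applies to a word with one state letter. Let~$\A$ be the ring generated by the letters, whose relations are the rules together with~$q_0=0$. Let~$w_n$ be the initial configuration. Then~$w_n=0$ in~$\A$ for~$n\in\mathcal{X}$.

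Let~$n\in\mathcal{Y}$. Call two words equivalent if they are connected by rules applied in either direction. By determinism, all words equivalent to~$w_n$ rewrite to the same final word. Hence there are finitely many of them, and none contains~$q_0$. The finite set~$\mathcal{F}$ of their subwords is a union of equivalence classes. Take the~$\mathbb{F}_2$-space with these classes as a basis. Multiply two classes by concatenation if the result is in~$\mathcal{F}$, and let the product be zero otherwise. This is a finite quotient~$\bar\A$ of~$\A$ in which~$w_n\ne0$.

The Steinberg group~$G=\mathrm{St}_4(\A)$ has generators~$x_{ij}(a)$, where~$a\in\A$ and~$1\leq i\ne j\leq4$, and relations
\begin{equation*}
x_{ij}(a)x_{ij}(b)=x_{ij}(a+b),\qquad [x_{ij}(a),x_{jk}(b)]=x_{ik}(ab),\qquad [x_{ij}(a),x_{kl}(b)]=1.
\end{equation*}
Here~$i\ne k$ in the second relation, and~$i\ne l$,~$j\ne k$ in the third. Krsti\'c and McCool~\cite{KM} proved that~$\mathrm{St}_4$ of a finitely presented ring is a finitely presented group. Fix a finite presentation of~$G$ whose generators include~$x_{ij}(a)$ for all letters~$a$; it does not depend on~$n$. The second relation expresses~$g_n=x_{12}(w_n)$ as a computable word in these generators. Let~$\A_n$ be obtained from the group ring~$\Z G$ by adding four generators~$b,c,b',c'$ and the relation
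\begin{equation}\label{Unit}
b(g_n-1)c+b'(g_n-1)c'=1.
\end{equation}
If~$n\in\mathcal{X}$, then~$g_n=1$, and so~$\A_n=0$.

If~$n\in\mathcal{Y}$, map~$G$ to the finite group~$\mathrm{GL}_4(\bar\A)$ by elementary matrices, and let the latter act on~$\Z^s$ by its regular representation. Then~$g_n$ permutes the basis without fixed points. A cycle of length~$l$ contributes~$l-1$ ones to the Smith normal form of~$g_n-1$, so this form has at least~$s/2$ ones. Therefore,~\eqref{Unit} has a solution in integer matrices.
\end{proof}

\subsection{From rings to systems}
\begin{Le}\label{Systems}
From a finite presentation of a ring~$\A$ one can compute a system that is feasible if~$\A$ has a homomorphism to some~$M_s(\Z)$,~$s\geq1$, and is obstructed if~$\A=0$.
\end{Le}
\begin{proof}
Introducing new generators for subwords, we may assume that the generators are~$a_0=1,a_1,\ldots,a_{m-1}$,~$m\geq2$, and that each relation has the form
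\begin{equation}\label{Relation}
a_i\lambda(a)=\lambda'(a),
\end{equation}
where~$\lambda$ and~$\lambda'$ are integer linear forms. Put~$k=2m$, and write the points of~$\Z^k$ as~$(X,Y)$ with~$X=(X_0,\ldots,X_{m-1})$ and~$Y=(Y_0,\ldots,Y_{m-1})$. Let~$\pi_0(X,Y)=(X_0,Y_0)$. The other maps are~$X$,~$Y$,~$X+Y$, and, for each relation~\eqref{Relation}, the map
\begin{equation}\label{RelationMap}
\big(\lambda(X)+Y_0,\ \lambda'(X)+Y_i\big),
\end{equation}
padded with zeros.

Suppose that matrices~$A_0=1,A_1,\ldots,A_{m-1}\in M_s(\Z)$ satisfy the relations. For a large~$M$, put~$\iota(x)=\sum_{l=1}^{s}M^{l-1}x_l$, and let~$E$ consist of the points
\begin{equation*}
X_i=\iota(A_ix),\qquad Y_i=\iota(A_iy),\qquad x,y\in[M]^s.
\end{equation*}
A translate of~$E$ lies in~$[N]^k$ with~$N\asymp M^s$, and~$|\pi_0E|=M^{2s}$. On~$E$, each of the other maps is a function of one of the vectors~$x$,~$y$,~$x+y$,~$\lambda(A)x+y$. Thus it takes~$O(M^s)$ values, and the system is feasible.

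Now suppose that the system is not obstructed. We will show that~$\A\ne0$. Along a sequence~$N\to\infty$ there are sets~$E$ with~$|\pi_0E|\gtrapprox N^2$ and~$|\pi_jE|\lessapprox N$ for~$j\geq1$. We pass to a subset on which~$\pi_0$ is injective and has the same image, and reduce everything modulo~$N$. All objects below depend on~$N$, and ``few'' means~$\lessapprox1$.

Call a map~$b\colon\Z_N\to\Z_N$ \emph{almost additive} if~$b(x)+b(y)-b(x+y)$ takes few values. If~$b$ is almost additive and~$c-c'$ takes few values, then so does~$b\circ c-b\circ c'$. Hence almost additive maps, modulo maps with few values, form a ring under addition and composition. In this ring~$1\ne0$. It suffices to satisfy the relations~\eqref{Relation} in it.

Regard~$E$ as a bipartite graph between the set~$A$ of all~$X$ and the set~$B$ of all~$Y$. Discarding at most half of the edges, we may assume that every~$Y\in B$ has~$\gtrapprox N$ neighbors. The graph has~$\gtrapprox N^2$ edges, while~$A$,~$B$, and the set of sums along the edges have~$\lessapprox N$ elements. By the Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequality (see Chapters~2 and~6 of~\cite{TV}), there is~$B'\subset B$ such that
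\begin{equation*}
|B'|\gtrapprox N\qquad\hbox{and}\qquad|hB'-hB'|\lessapprox N\quad\hbox{for each fixed }h,
\end{equation*}
where~$hB'$ is the~$h$-fold sumset. There are~$\gtrapprox N^2$ edges ending in~$B'$. Since~$\pi_0$ is injective, the coordinate~$Y_0$ takes~$\gtrapprox N$ values on~$B'$.

Call a subset of~$\Z_N^m$ \emph{controlled} if it is covered by few translates of~$hB'-hB'$ for a fixed~$h$. Sums and differences of controlled sets are controlled. A controlled set~$S$ has few points~$z$ with~$z_0=0$. Indeed, the sums of these points with points of~$B'$ having distinct coordinates~$Y_0$ are all different, while~$|S+B'|\lessapprox N$.

If~$T\subset\Z_N$ and~$|T|\gtrapprox N$, then few translates of~$T-T$ cover~$\Z_N$ (consider a maximal disjoint family of translates of~$T$). Consequently, there is a map~$a=(a_0,\ldots,a_{m-1})\colon\Z_N\to\Z_N^m$ with controlled image and with~$a_0(x)=x$. By the previous paragraph,
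\begin{equation}\label{Graph}
z-a(z_0)\ \hbox{ takes few values on any controlled set.}
\end{equation}
Applying this to~$z=a(x)+a(y)$, we see that each~$a_i$ is almost additive.

Let~$B_X$ be the set of neighbors of~$X$ in~$B'$, and let~$A'$ consist of those~$X\in A$ for which~$|B_X|$ is at least half of its average. Then~$|B_X|\gtrapprox N$ for~$X\in A'$. The set~$A'$ meets~$\gtrapprox N^2$ edges, so~$X_0$ takes~$\gtrapprox N$ values on~$A'$. The sets~$X+B_X$,~$X\in A'$, lie in a set of size~$\lessapprox N$. Thus a maximal disjoint family of them has few members, which shows that~$A'$ is controlled.

We repeat the last argument for the map~\eqref{RelationMap}, which is injective on~$\{X\}\times B_X$. It shows that the pairs~$(\lambda(X),\lambda'(X))$,~$X\in A'$, lie in few translates of~$\{(z_0,z_i)\mid z\in B'-B'\}$. By~\eqref{Graph} and almost additivity, both~$\lambda'(X)-a_i(\lambda(X))$ and~$X-a(X_0)$ take few values on~$A'$. Hence the almost additive map~$a_i\circ\lambda(a)-\lambda'(a)$ takes few values on a set~$T$ with~$|T|\gtrapprox N$. Then it takes few values on~$T-T$, and therefore on~$\Z_N$. This is the relation~\eqref{Relation}.
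\end{proof}

\section{Combinatorial part}\label{SComb}
A \emph{family} is a finite collection~$u=(u_\alpha)$ of Schwartz functions on~$\R^e$, each equipped with a \emph{label}~$\theta_\alpha\in[0,1]^K$. Labels may repeat. For a polynomial~$p(\theta,\xi)$, we write
\begin{equation*}
pu=\big(p(\theta_\alpha,\partial)u_\alpha\big)_\alpha,\qquad |u|=\Big(\sum_\alpha|u_\alpha|^2\Big)^{\frac12},\qquad\tn{u}=\int_{\R^e}|u|.
\end{equation*}

Fix a system. The points of~$\R^e$ will be~$z=(t,x)$, where
\begin{equation*}
t=(t_0,\ldots,t_r)\in\R^{r+1},\qquad x=(x_0,x_1,\ldots,x_r,x_{r+1})\in\R^2\times(\R^m)^r\times\R.
\end{equation*}
The labels will be~$\theta=(\vartheta,\omega_1,\ldots,\omega_r,\omega_{r+1})\in[0,1]^k\times([0,1]^m)^r\times[0,1]$. Define the velocity~$v_0(\theta)=(\pi_0\vartheta,\omega_1,\ldots,\omega_{r+1})$. For~$1\leq j\leq r$, let~$v_j(\theta)$ have~$\pi_j\vartheta$ in the block~$x_j$ and zeros elsewhere. Put
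\begin{equation*}
L_i=1+\partial_{t_i}+v_i(\theta)\cdot\nabla_x,\qquad p_0=\prod_{i=0}^rL_i,\qquad p_j=\prod_{i\ne j}L_i\quad(1\leq j\leq r).
\end{equation*}
The linear map~$\xi_\alpha(z)=x-\sum_it_iv_i(\theta_\alpha)$ is constant along the directions of transport.

Let~$N$ be a large integer. To the~$l$-th scalar coordinate~$x^{(l)}$ of~$x$ we assign the resolution~$N_l=N$, except that the last coordinate~$x_{r+1}$ gets the resolution~$N^3$. Then~$\prod_lN_l=N^\nu$ with~$\nu=rm+5$. Put~$\|x\|_N=\sum_lN_l|x^{(l)}|$ and~$d_l=N_l^{-1}\partial/\partial x^{(l)}$. We will compare~$\tn{u}$ with
\begin{equation}\label{RN}
\mathcal{R}_N(u)=\sum_{j=0}^r\lambda_j\sum_{I}\tn{\textstyle\prod_{l\in I}d_l\;p_ju},\qquad \lambda_0=N^{\frac{\nu}{2}},\quad\lambda_1=\ldots=\lambda_r=N^{\frac{\nu-1}{2}},
\end{equation}
where~$I$ runs through all sets of scalar coordinates of~$x$.

\subsection{Feasible systems}
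\begin{Le}\label{Feasible}
If the system is feasible, then for arbitrarily large~$N$ there is a non-zero family~$u$ such that~$\mathcal{R}_N(u)\lesssim\tn{u}$ and~$\tn{\partial^\beta u}\lesssim_\beta N^{3|\beta|}\tn{u}$ for all~$\beta$.
\end{Le}
\begin{proof}
We may assume that~$\pi_0$ is injective on~$E$. Take all labels with~$\vartheta\in N^{-1}E$, with~$\omega_j\in N^{-1}[N]^m$ for~$j\leq r$, and with~$\omega_{r+1}\in N^{-3}[N^3]$. Their number~$M$ is comparable to~$N^\nu$. Take a smooth probability density supported in a small ball. Compress it by~$N^3$ in~$t$ and by~$N_l$ in~$x^{(l)}$, preserving the integral, and call the result~$\Phi$. If the ball is small enough, then~$|t_0|\leq1$ and~$\|\xi_\alpha(z)\|_N\leq\frac13$ on the support of~$\Phi$.

Let~$u_\alpha=p_0(\theta_\alpha,\partial)^{-1}\Phi$. The operator~$L_i^{-1}$ is the convolution with the exponential distribution on a ray in the direction of transport. Hence~$u_\alpha$ is a probability density supported where~$\|\xi_\alpha\|_N\leq\frac13$, and its integral over~$\{t_0\geq1\}$ is at least~$e^{-2}$. The supports are disjoint in this half-space. Indeed, at a common point of two of them, the block~$x_0$ shows that the labels have the same~$\pi_0\vartheta$, and so the same~$\vartheta$. The other blocks then show that all the~$\omega_j$ coincide. Therefore,~$\tn{u}\gtrsim M$. Clearly,~$\tn{\partial^\beta u}\lesssim_\beta MN^{3|\beta|}$.

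Since~$p_0u_\alpha=\Phi$, the terms of~\eqref{RN} with~$j=0$ are~$O(\lambda_0M^{1/2})=O(M)$. For~$j\geq1$, the function~$p_ju_\alpha=L_j^{-1}\Phi$ depends only on~$\pi_j\vartheta$. Let~$M_h$ be the number of labels with~$\pi_j\vartheta=h$. The corresponding terms of~\eqref{RN} are at most a constant times
\begin{equation*}
\lambda_j\sum_hM_h^{\frac12}\leq\lambda_j\big(|\pi_jE|\,M\big)^{\frac12}\lesssim M.\qedhere
\end{equation*}
\end{proof}

\subsection{Obstructed systems}
\begin{Le}\label{Obstructed}
If the system is obstructed, then there is~$\eps>0$ such that~$\tn{u}\lesssim N^{-\eps}\mathcal{R}_N(u)$ for all large~$N$ and all families~$u$.
\end{Le}
\begin{proof}
\emph{Duality.} Let~$J=\prod_l(1+d_l)$. The inverse of~$Jp_j(\theta_\alpha,\partial)$ is the convolution with the law of a random vector~$\zeta_{j,\alpha}$. This vector is a sum of independent exponential steps, one for each factor of~$Jp_j$. For~$j=0$, its law has a density on~$\R^e$. For~$j\geq1$, it has a density on the hyperplane~$t_j=0$. In both cases the density at~$z=(t,x)$ is at most
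\begin{equation}\label{Density}
N^\nu\exp\Big(-\sum_i|t_i|-\|\xi_\alpha(z)\|_N\Big)\leq N^\nu e^{-c|z|}.
\end{equation}
For a collection~$\varphi=(\varphi_\alpha)$ of non-negative Borel functions, put~$(K_j\varphi)_\alpha(z)=\E\varphi_\alpha(z+\zeta_{j,\alpha})$. Then
\begin{equation}\label{Duality}
\sum_\alpha\int|u_\alpha|\varphi_\alpha\leq\int|Jp_ju|\,|K_j\varphi|.
\end{equation}

Let~$\Q$ be a unit cube, let~$|\varphi|\leq\chi_\Q$, and let~$Z=\{z\mid\dist(z,\Q)\leq\log^2N\}$. Put~$\eta=\frac{\gamma}{8m}$. We will split~$\varphi$ into non-negative parts~$\varphi^0,\ldots,\varphi^r$ such that
\begin{equation}\label{Goal}
|K_j\varphi^j(z)|^2\lessapprox N^{-\eta}\lambda_j^2,\qquad z\in Z.
\end{equation}
This suffices. Indeed, Jensen's inequality and~\eqref{Density} give~$|K_j\varphi^j(z)|^2\leq N^\nu e^{-c\dist(z,\Q)}$ for all~$z$. So~\eqref{Goal} holds outside~$Z$ as well, and a weighted geometric mean of the two bounds yields
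\begin{equation*}
|K_j\varphi^j(z)|\lesssim N^{-\eps}\lambda_je^{-c'\dist(z,\Q)}
\end{equation*}
for some~$\eps,c'>0$. It remains to take~$\varphi_\alpha=\chi_\Q|u_\alpha|/|u|$, apply~\eqref{Duality} to each part, and sum over a grid of cubes.

\emph{Bushes.} For a set~$U$ of pairs~$(\alpha,z')$ with~$z'=(t',x')\in\Q$, define
\begin{equation*}
\m(U)=\sum_\alpha\int\chi_U(\alpha,z')\varphi_\alpha^2(z')\,dz'.
\end{equation*}
Let~$\m_{j,s}(U)$ be the same expression with the integral taken over the hyperplane~$t_j'=s$. Since~$|\varphi|\leq1$, each of these quantities is at most the corresponding volume of the set of points~$z'$ that occur in~$U$. The \emph{bush} centered at~$z$ is the set
\begin{equation*}
B(z)=\{(\alpha,z')\mid z'\in\Q,\ \|\xi_\alpha(z'-z)\|_N\leq2\log N\}.
\end{equation*}
By Jensen's inequality and~\eqref{Density},
\begin{equation}\label{BushBound}
\begin{aligned}
|K_0(\varphi\chi_U)(z)|^2&\leq N^\nu\big(\m(U\cap B(z))+N^{-2}\big),\\
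|K_j(\varphi\chi_U)(z)|^2&\leq N^\nu\big(\m_{j,t_j}(U\cap B(z))+N^{-2}\big),\qquad j\geq1.
\end{aligned}
\end{equation}
We remove bushes greedily, as in~\cite{Bourgain}. While some bush centered in~$Z$ has mass greater than~$N^{-\eta}$ outside the bushes already selected, we select it. At most~$N^\eta$ bushes are selected. The pairs outside all of them go to~$\varphi^0$. By~\eqref{BushBound}, their contribution satisfies~\eqref{Goal}.

\emph{Splitting a bush.} Let~$B=B(z^*)$ be a selected bush; a pair that lies in several of them is assigned according to the first one. Choose~$n_\alpha\in[N]^k$ with~$|N\vartheta_\alpha-n_\alpha|\lesssim1$. For~$j\geq1$, let~$B_{j,h}$ be the part of~$B$ where~$\pi_jn_\alpha=h$. Call~$h$ \emph{heavy for~$j$} if~$\m(B_{j,h})>N^{-1-\gamma}$. There are at most~$N^{1+\gamma}$ such values. Let~$E$ be the set of all~$n\in[N]^k$ such that~$\pi_jn$ is heavy for~$j$, for every~$j\geq1$. The system is obstructed, so~$|\pi_0E|\leq N^{2-\gamma}$. On~$B$ we have
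\begin{equation*}
x_0'=x_0^*+(t_0'-t_0^*)N^{-1}\pi_0n_\alpha+O(N^{-1}\log^2N).
\end{equation*}
By the volume bound, the pairs in~$B$ with~$n_\alpha\in E$ have mass~$\lessapprox N^{-\gamma}$. They go to~$\varphi^0$. Their total mass over all the bushes is~$\lessapprox N^{\eta-\gamma}\leq N^{-\eta}$, which agrees with~\eqref{Goal}.

If~$n_\alpha\notin E$, choose~$j$ such that~$h=\pi_jn_\alpha$ is not heavy for~$j$. Call a time~$s$ \emph{bad} for~$\alpha$ if
\begin{equation*}
|s-t_j^*|\leq N^{-2\eta}\qquad\hbox{or}\qquad\m_{j,s}(B_{j,h})>N^{-1-\frac{\gamma}{2}}.
\end{equation*}
By Chebyshev's inequality, the bad times have measure at most~$3N^{-2\eta}$. A pair~$(\alpha,z')\in B$ goes to~$\varphi^0$ if~$t_j'$ is bad, and to~$\varphi^j$ otherwise.

Let~$U_{\mathrm{bad}}$ be the set of pairs with bad times, collected over all the bushes. For each~$\alpha$ and~$z$, the pair~$(\alpha,z+\zeta_{0,\alpha})$ lies in~$U_{\mathrm{bad}}$ with probability at most~$3N^{-\eta}$. By the Cauchy--Schwarz inequality and~\eqref{Density},
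\begin{equation*}
|K_0(\varphi\chi_{U_{\mathrm{bad}}})(z)|^2\leq3N^{-\eta}\sum_\alpha\E\varphi_\alpha^2(z+\zeta_{0,\alpha})\leq3N^{\nu-\eta}.
\end{equation*}
This completes the proof of~\eqref{Goal} for~$j=0$.

\emph{The parts with~$j\geq1$.} Let~$U$ be the set of pairs sent from~$B(z^*)$ to~$\varphi^j$. There are at most~$N^\eta$ bushes, so by~\eqref{BushBound} it is enough to prove that
\begin{equation}\label{Slice}
\m_{j,t_j}(U\cap B(z))\lessapprox N^{-1-2\eta},\qquad z\in Z.
\end{equation}
Every index~$\alpha$ that occurs in both~$B(z)$ and~$B(z^*)$ satisfies~$\|\xi_\alpha(z-z^*)\|_N\leq4\log N$.

Suppose that~$|t_0-t_0^*|\geq N^{-1}$. The last coordinate has resolution~$N^3$, so~$\omega_{r+1}$ is confined to an interval of length~$\lessapprox N^{-2}$. For a fixed~$t_0'$, the same is then true of~$x_{r+1}'$. The volume bound gives~\eqref{Slice}.

Suppose that~$|t_0-t_0^*|<N^{-1}$. Then the block~$x_j$ gives
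\begin{equation*}
(t_j-t_j^*)\pi_j\vartheta_\alpha=x_j-x_j^*+O(N^{-1}\log N).
\end{equation*}
Only the indices for which~$t_j$ is not bad contribute to~\eqref{Slice}. For them~$|t_j-t_j^*|>N^{-2\eta}$, so~$\pi_jn_\alpha$ takes~$\lessapprox N^{2\eta m}=N^{\gamma/4}$ values. Each value contributes at most~$N^{-1-\gamma/2}$. Since~$\gamma/4\geq2\eta$, we obtain~\eqref{Slice} again.
\end{proof}

\section{Fourier analytic part}\label{SFourier}
For~$0<\delta\leq\frac12$ and~$\psi\in C_0^\infty(\R^2)$, consider the square function
\begin{equation*}
S_\psi f=\Big(\sum_{k\in\Z^2}|\psi(D/\delta-k)f|^2\Big)^{\frac12}.
\end{equation*}
We call~$\psi$ a \emph{partition window} if its integer translates sum to one. The analog of the next lemma in~$L_p$,~$\frac43\leq p\leq4$, is classical. We do not know a reference for~$p=1$.

\begin{Le}\label{Circle}
Let~$f$ be a Schwartz function on~$\R^2$ with spectrum in the annulus~$\big||\zeta|^2-1\big|\leq\delta^2$. Then~$\|S_\psi f\|_1\lessapprox\|f\|_1$. If~$\psi$ is a partition window, then also~$\|f\|_1\lessapprox\|S_\psi f\|_1$.
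\end{Le}
\begin{proof}
Split the plane into squares~$B$ of side~$1/\delta$, and put~$\|f\|_{(p)}=\sum_B|B|^{1-1/p}\|f\|_{L_p(B)}$. By H\"older's inequality,
\begin{equation}\label{Holder}
\|f\|_1\leq\|f\|_{(2)}\leq\|f\|_1^{\frac13}\|f\|_{(4)}^{\frac23}\leq\|f\|_{(4)}.
\end{equation}
The numbers~$\psi(D/\delta-k)f(x)$ are the values, on the lattice~$\delta\Z^2$, of the Fourier transform of the function~$y\mapsto\delta^2\check\psi(\delta y)f(x-y)$. Bessel's inequality on each square gives
\begin{equation*}
S_\psi f(x)\lesssim\sum_B\big(1+\delta\dist(x,B)\big)^{-10}|B|^{-\frac12}\|f\|_{L_2(B)}.
\end{equation*}
Thus~$\|S_\psi f\|_1\lesssim\|f\|_{(2)}$ for any~$\psi$. We will prove that
\begin{equation}\label{LocalL4}
\|f\|_{(4)}\lessapprox\|S_\psi f\|_1\qquad\hbox{for a partition window }\psi.
\end{equation}
This contains the second claim. Together with~\eqref{Holder}, it gives~$\|f\|_{(4)}\lessapprox\|f\|_1^{1/3}\|f\|_{(4)}^{2/3}$. Hence~$\|f\|_{(4)}\lessapprox\|f\|_1$, and the first claim follows.

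There are~$O(1/\delta)$ non-zero functions~$f_k=\psi(D/\delta-k)f$. The spectrum of~$f_k$ lies in an~$O(\delta)\times O(\delta^2)$ rectangle tangent to the unit circle. Let~$T_k$ be the dual~$\delta^{-1}\times\delta^{-2}$ rectangle centered at zero, let~$|\cdot|_k$ be the norm whose unit ball is~$T_k$, and let~$A_k$ be the convolution with~$|T_k|^{-1}(1+|x|_k)^{-10}$. We use two theorems of C\'ordoba and Fefferman~\cite{Cordoba,Fefferman2}:
\begin{equation}\label{CF}
\big\|\sup_kA_k|g|\big\|_2\lessapprox\|g\|_2,\qquad\Big\|\sum_kg_k\Big\|_4\lesssim\Big\|\Big(\sum_k|g_k|^2\Big)^{\frac12}\Big\|_4.
\end{equation}
The first is the bound for the planar Kakeya maximal function, summed over the dyadic dilates of the rectangles. In the second,~$g_k$ is any function with spectrum in a fixed dilate of the~$k$-th tangent rectangle.

Put~$f_k^*(x)=\sup_y|f_k(y)|(1+|x-y|_k)^{-20}$. The function~$f_k$ is reproduced by a Schwartz kernel adapted to~$T_k$, so
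\begin{equation*}
f_k^*(x)\lesssim\frac{1}{|T_k|}\int|f_k(y)|(1+|x-y|_k)^{-20}\,dy\leq f_k^*(x)^{\frac12}A_k\big(|f_k|^{\frac12}\big)(x).
\end{equation*}
The map~$(g_k)\mapsto(A_kg_k)$ has norm~$\lessapprox1$ on~$L_2(\ell_2)$ and on~$L_2(\ell_\infty)$, and hence on~$L_2(\ell_4)$. Taking~$g_k=|f_k|^{1/2}$, we get
\begin{equation}\label{Peetre}
\Big\|\Big(\sum_k(f_k^*)^2\Big)^{\frac12}\Big\|_1\lessapprox\|S_\psi f\|_1.
\end{equation}

For each~$k$, tile the plane by translates~$T$ of~$T_k$, with centers~$x_T$. Take a partition of unity~$\{\phi_T\}$ formed by translates of a Schwartz function adapted to~$T_k$ whose spectrum lies in the dual~$\delta\times\delta^2$ rectangle. Put~$f_T=\phi_Tf_k$ and~$c_T=\inf_Tf_k^*$. Then
\begin{equation}\label{Packet}
|f_T(x)|\lesssim_Mc_T(1+|x-x_T|_k)^{-M}\qquad\hbox{for every }M.
\end{equation}
By~\eqref{Peetre}, the function~$\sigma=(\sum_Tc_T^2\chi_T)^{1/2}$ satisfies~$\|\sigma\|_1\lessapprox\|S_\psi f\|_1$.

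We now group the rectangles as in the atomic decomposition of Chang and Fefferman~\cite{ChF}. Let~$\Omega_j=\{\sigma>2^j\}$,~$j\in\Z$. Let~$\mathcal{T}_j$ consist of those~$T$ for which~$|T\cap\Omega_j|>\frac12|T|\geq|T\cap\Omega_{j+1}|$. Each~$T$ with~$c_T>0$ belongs to exactly one~$\mathcal{T}_j$. Fix~$\eps>0$, and put
\begin{equation*}
f^j=\sum_{T\in\mathcal{T}_j}f_T,\qquad\Omega_j^*=\bigcup_{T\in\mathcal{T}_j}4\delta^{-\eps}T,
\end{equation*}
where rectangles are dilated about their centers. On~$\Omega_j^*$ we have~$\sup_kA_k\chi_{\Omega_j}\gtrsim\delta^{10\eps}$. Thus~$|\Omega_j^*|\lessapprox\delta^{-20\eps}|\Omega_j|$. By~\eqref{CF},~\eqref{Packet}, and duality, there is~$g\geq0$ with~$\|g\|_2=1$ such that
\begin{equation*}
\begin{split}
\|f^j\|_4^2&\lesssim\sum_{T\in\mathcal{T}_j}c_T^2\int g(x)(1+|x-x_T|_k)^{-10}\,dx\\
&\lesssim\sum_{T\in\mathcal{T}_j}c_T^2\int_{T\setminus\Omega_{j+1}}A_kg\leq\int_{\Omega_j^*\setminus\Omega_{j+1}}\sigma^2\sup_kA_kg\lessapprox4^j|\Omega_j^*|^{\frac12}.
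\end{split}
\end{equation*}
The squares~$B\subset\Omega_j^*$ therefore contribute at most~$|\Omega_j^*|^{3/4}\|f^j\|_4\lessapprox2^j|\Omega_j^*|$ to~$\|f^j\|_{(4)}$. The other squares do not meet~$\delta^{-\eps}T$ for any~$T\in\mathcal{T}_j$. By~\eqref{Packet}, they contribute~$O_\eps(\delta\sum_{T\in\mathcal{T}_j}c_T|T|)$. Since~$\sum_j2^j|\Omega_j|\lesssim\|\sigma\|_1$ and~$\delta\sum_Tc_T|T|\lesssim\|\sigma\|_1$, summation over~$j$ gives~$\|f\|_{(4)}\lessapprox\delta^{-20\eps}\|\sigma\|_1$. The number~$\eps$ is arbitrary, and~\eqref{LocalL4} is proved.
\end{proof}

\begin{Cor}\label{Tensor}
Lemma~\ref{Circle} holds for Schwartz functions on~$\R^e\times(\R^2)^K$ whose spectrum lies in the annulus in each of the~$K$ planes. Here~$\psi$ is a tensor product of~$K$ windows, and~$k\in\Z^{2K}$.
\end{Cor}
\begin{proof}
By Khintchine's inequality, the lemma compares~$\|f\|_1$ with~$\E\|\sum_k\pm\psi(D/\delta-k)f\|_1$. Apply it in each plane in turn, with independent signs, and use Khintchine's inequality for products of independent signs.
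\end{proof}

\section{Proof of Theorem~\ref{Main}}\label{SProof}
Let~$q_1,q_2,\ldots$ be a finite list of integer polynomials in~$(\theta,\xi)\in\R^K\times\R^e$, and let~$a_1,a_2,\ldots$ be integers. Assume that the list contains all monomials~$\xi^\beta$ with~$|\beta|\leq\max_j\deg_\xi q_j$, including~$1$. For~$\Lambda\geq2$, let~$C(\Lambda)$ be the best constant such that all families satisfy
\begin{equation}\label{Vector}
\tn{u}\leq C(\Lambda)\sum_j\Lambda^{a_j}\tn{q_ju}.
\end{equation}

\begin{Le}\label{Transference}
From the~$q_j$ and~$a_j$ one can compute an inequality of the form~\eqref{Domination}, with integer coefficients, that has the following properties. If~$C(2^n)\lesssim2^{-\eps n}$ for some~$\eps>0$, then it is true. If it is true, then~$C(\Lambda)\to0$ as~$\Lambda\to\infty$.
\end{Le}
\begin{proof}
By density, it makes no difference whether~\eqref{Domination} is tested on~$C_0^\infty$ or on Schwartz functions.

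\emph{Removing the labels.} Add variables~$s=(s_1,\ldots,s_K)$, where~$s_i=(s_{i,1},s_{i,2})\in\R^2$. Let~$H_i=1+\Delta_{s_i}$, and let~$\tilde q_j$ be the operator~$q_j(\theta,\partial_z)$ with each~$\theta_i$ replaced by~$-\partial^2/\partial s_{i,1}^2$. Put~$a=\max_j|a_j|$ and~$b=6K(2a+1)+a+1$. Let~$C_1(\Lambda)$ be the best constant in the scalar inequality
\begin{equation}\label{Scalar}
\|U\|_1\leq C_1(\Lambda)\,\mathcal{S}(U),\qquad\mathcal{S}(U)=\sum_j\Big(\Lambda^{a_j}\|\tilde q_jU\|_1+\Lambda^b\sum_i\|H_i\tilde q_jU\|_1\Big).
\end{equation}
We claim that
\begin{equation}\label{Comparison}
C(\Lambda)\lesssim C_1(\Lambda)\lessapprox C(\Lambda)+\Lambda^{-1}.
\end{equation}

The first inequality follows by the randomization argument used in~\cite{Fefferman1}. Given a family, choose~$\zeta_\alpha\in(S^1)^K$ such that the squares of the first coordinates of its~$K$ components form the label~$\theta_\alpha$. Take a bump function~$\phi$ and substitute
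\begin{equation*}
U(z,s)=L^{-2K}\phi(s/L)\sum_\alpha\pm e^{i\zeta_\alpha\cdot s}u_\alpha(z)
\end{equation*}
into~\eqref{Scalar}. Average over the signs and let~$L\to\infty$. The terms with~$H_i$ tend to zero, and Khintchine's inequality gives~\eqref{Vector} with the constant~$O(C_1(\Lambda))$.

To prove the second inequality, put~$\delta=\Lambda^{-2a-1}$. Let~$\chi\in C_0^\infty(-1,1)$ equal one near zero, and let~$V=\prod_i\chi(H_i/\delta^2)U$. The~$L_1$ norm of a kernel on the plane is controlled by the~$W_2^2$ norm of its symbol. Hence both~$\chi(H_i/\delta^2)$ and~$(1-\chi(H_i/\delta^2))H_i^{-1}$ have norm~$O(\delta^{-6})$ on~$L_1$, and
\begin{equation*}
\|\tilde q_j(U-V)\|_1\lesssim\delta^{-6K}\sum_i\|H_i\tilde q_jU\|_1\leq\Lambda^{-a-1}\mathcal{S}(U).
\end{equation*}
In particular,
\begin{equation}\label{UV}
\|U-V\|_1\lesssim\Lambda^{-1}\mathcal{S}(U)\qquad\hbox{and}\qquad\sum_j\Lambda^{a_j}\|\tilde q_jV\|_1\lesssim\mathcal{S}(U).
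\end{equation}

Let~$\psi$ be a tensor product of partition windows, and let~$V_k=\psi(D_s/\delta-k)V$. If~$V_k\ne0$, choose a point of~$(S^1)^K$ within~$O(\delta)$ of~$\delta k$, and let~$\theta_k$ be the corresponding label. Apply~\eqref{Vector} to the family~$(V_k(\cdot,s))_k$ and integrate in~$s$. By Corollary~\ref{Tensor},
\begin{equation*}
\|V\|_1\lessapprox C(\Lambda)\sum_j\Lambda^{a_j}\Big\|\Big(\sum_k|q_j(\theta_k,\partial_z)V_k|^2\Big)^{\frac12}\Big\|_1.
\end{equation*}
Expanding the symbol of~$\tilde q_j$ about the frequency~$\delta k$, we obtain a finite sum
\begin{equation*}
q_j(\theta_k,\partial_z)V_k=\psi(D_s/\delta-k)\tilde q_jV+\sum_{\mu,\beta}c_{j,k,\mu,\beta}\,\psi_\mu(D_s/\delta-k)\partial_z^\beta V,
\end{equation*}
where~$\psi_\mu(\zeta)=\zeta^\mu\psi(\zeta)$, the coefficients are~$O(\delta)$, and all the monomials~$\xi^\beta$ belong to our list. Corollary~\ref{Tensor}, now used in the opposite direction, yields
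\begin{equation*}
\|V\|_1\lessapprox C(\Lambda)\Big(\sum_j\Lambda^{a_j}\|\tilde q_jV\|_1+\Lambda^a\delta\sum_\beta\|\partial_z^\beta V\|_1\Big).
\end{equation*}
Since~$\Lambda^a\delta\leq\Lambda^{-a}$, the second term is dominated by the first. Together with~\eqref{UV}, this proves~\eqref{Comparison}.

\emph{Removing the parameter.} Write~$\mathcal{S}(U)=\sum_l\Lambda^{b_l}\|S_lU\|_1$. The operators~$S_l$ have integer coefficients and do not depend on~$\Lambda$. Add variables~$y\in\R^2$ and~$\tau\in\R$, and put~$G=1-\Delta_y$ and~$T=1-\partial_\tau^2$. Choose a natural number~$c$ with~$c+b_l\geq1$ for all~$l$. The required inequality is
\begin{equation}\label{Final}
\|T^c\partial_{y_1}\partial_{y_2}W\|_1\lesssim\sum_l\Big(\|T^{c+b_l}GS_lW\|_1+\|T^{c+b_l-1}G^2S_lW\|_1\Big).
\end{equation}

Suppose that~$C(2^n)$ decays exponentially. By~\eqref{Comparison}, so does~$C_1(2^n)$. Decompose~$W=\sum_{n\geq1}W_n$ smoothly in the frequency of~$\tau$, so that the symbol of~$T$ is comparable to~$2^n$ on the spectrum of~$W_n$. For functions with such spectrum, a power of~$T$ multiplies the~$L_1$ norm by the same power of~$2^n$, up to constants. A dyadic decomposition in the frequency of~$y$ gives
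\begin{equation*}
\|\partial_{y_1}\partial_{y_2}F\|_1\lesssim n\|GF\|_1+2^{-n}\|G^2F\|_1.
\end{equation*}
Apply~\eqref{Scalar} with~$\Lambda=2^n$ to~$\partial_{y_1}\partial_{y_2}W_n$, integrate in~$y$ and~$\tau$, and use the last inequality with~$F=S_lW_n$. We find that~$\|T^c\partial_{y_1}\partial_{y_2}W_n\|_1$ is at most~$O(nC_1(2^n))$ times the right hand side of~\eqref{Final}. Summation over~$n$ proves~\eqref{Final}.

Conversely, suppose that~\eqref{Final} holds. Substitute~$W=U(z,s)g(y)e^{i\lambda\tau}\phi(\tau/L)$, where~$1+\lambda^2=\Lambda$, and let~$L\to\infty$. This gives
\begin{equation*}
C_1(\Lambda)\|\partial_{y_1}\partial_{y_2}g\|_1\lesssim\|Gg\|_1+\Lambda^{-1}\|G^2g\|_1
\end{equation*}
with a constant independent of~$g$ and~$\Lambda$. Hence~$\limsup_{\Lambda\to\infty}C_1(\Lambda)\lesssim\inf_g\|Gg\|_1/\|\partial_{y_1}\partial_{y_2}g\|_1$. The infimum is zero by Theorem~\ref{OrnsteinTh} and rescaling. By~\eqref{Comparison},~$C(\Lambda)\to0$.
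\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Given~$n$, compute the ring~$\A_n$ of Lemma~\ref{Rings} and the system that Lemma~\ref{Systems} associates with it. With~$N=\Lambda^2$, the functional~\eqref{RN} has the form~$\sum_j\Lambda^{a_j}\tn{q_ju}$ with integer polynomials~$q_j$ and integers~$a_j$. Let~$M$ be the largest order of these operators. Add to the list all monomials~$\xi^\beta$,~$|\beta|\leq M$, with the weight~$\Lambda^{-6M}$, and compute the inequality of Lemma~\ref{Transference}.

If~$n\in\mathcal{X}$, the system is obstructed. By Lemma~\ref{Obstructed},~$C(\Lambda)\lesssim\Lambda^{-2\eps}$ for integer~$\Lambda$, and the inequality is true. If~$n\in\mathcal{Y}$, the system is feasible. By Lemma~\ref{Feasible},~$C(\Lambda)$ does not tend to zero, and the inequality is false. An algorithm deciding~\eqref{Domination} would thus provide a computable set that contains~$\mathcal{X}$ and is disjoint from~$\mathcal{Y}$.
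\end{proof}

\begin{Rem}
The inequality constructed above is provable for~$n\in\mathcal{X}$ and refutable for~$n\in\mathcal{Y}$. Hence, if ZFC is consistent, some instance of~\eqref{Domination} can be neither proved nor disproved in it. Otherwise, a search through all proofs would separate~$\mathcal{X}$ from~$\mathcal{Y}$.
\end{Rem}

\section{Proof of Theorem~\ref{Dimension}}\label{SDim}
The idea is that a measure of dimension two must select one of finitely many directions at almost every scale~$2^{-k}$. The constraint will relate the directions at the scales~$2^{-k}$,~$2^{-2k}$, and~$2^{-3k}$, and multiplication of~$k$ by~$2$ and~$3$ will play the role of the two shifts of~$\Z^2$.

Duplicating a color if necessary, we assume that the colors are~$1,\ldots,m$, where~$m-1$ is a positive multiple of~$12$. For~$\rho\in\{1,2,3\}$, call a pair~$(c,c')$ of colors \emph{$\rho$-forbidden} if, respectively,~$c\ne c'$,~$(c,c')\notin\mathcal{H}$, or~$(c,c')\notin\mathcal{V}$. Define the following polynomials on~$\R^2$:
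\begin{equation*}
\ell_c(\xi)=\xi_2-c\xi_1,\qquad p=\prod_c\ell_c,\qquad p_c=p/\ell_c.
\end{equation*}
We write the points of~$\R^2\times\R^2$ as~$(x,y)$ and the frequencies as~$(\xi,\eta)$. Consider a list of pairs~$(P_j,Q_j)$. It contains two \emph{pure} pairs,
\begin{equation*}
\big(1+|\xi|^{2m},\ p(\xi)^2\big)\qquad\hbox{and}\qquad\big(1+|\eta|^{2m},\ p(\eta)^2\big).
\end{equation*}
For each~$\rho$ and each~$\rho$-forbidden~$(c,c')$, it also contains the \emph{mixed} pair
\begin{equation*}
\big(1+|\xi|^{m_\rho}+|\eta|^{m_\rho/\rho},\ p_c(\xi)p_{c'}(\eta)\big),\qquad m_\rho=(m-1)(1+\rho).
\end{equation*}
All the exponents are even integers. The collection~$R$ is indexed by the subsets~$J$ of this list:
\begin{equation*}
R_J=\prod_{j\in J}Q_j\prod_{j\notin J}P_j.
\end{equation*}
Every~$\mu\in\BV(R)$ satisfies
\begin{equation}\label{Constraint}
Q_j(D)\mu_J=P_j(D)\mu_{J\cup\{j\}},\qquad j\notin J.
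\end{equation}

\subsection{From measures to tilings}
Suppose that~$\kappa=\kappa(R)\leq2$. We prove that~$\kappa=2$ and that a tiling exists. The argument uses averages of entropy over scales, in the manner of~\cite{HS}.

Shift the dyadic grid by a random vector uniformly distributed in~$[0,1]^4$. A \emph{box of level~$(k,l)$} is a product of squares of the shifted grid with sides~$2^{-k}$ and~$2^{-l}$. For a measure~$\mu$ and a box~$B$, let~$\mu^B$ be the restriction of~$\mu$ to~$B$, divided by~$|\mu|(B)$ and rescaled to~$[0,1]^4$. Given~$n$, we consider five \emph{paths} of levels:
\begin{equation*}
(k,n)\ \hbox{ and }\ (n,k),\quad 0\leq k\leq n;\qquad\qquad(k,\rho k),\quad 0\leq k\leq n/\rho,\quad\rho=1,2,3.
\end{equation*}
Let~$\sigma$ be a probability measure. Choose the shift, a point with law~$\sigma$, and a uniformly distributed level on a path independently. The box of this level containing the point will be called the \emph{random box} on the path.

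\begin{Le}\label{Localization}
There exist a unit vector~$a$, integers~$n_i\to\infty$, measures~$\mu_i\in\BV(R)$ of total variation one, and probability measures~$\sigma_i\leq n_i^2|\mu_i|$ with the following properties. The measure~$\sigma_i$ is carried by a set of diameter at most one that is covered by~$2^{(\kappa+o(1))n_i}$ balls of radius~$2^{-n_i}$. On each path, the random box~$B$ defined by~$\sigma_i$ and~$n_i$ satisfies~$\E\big\|\mu_i^B-a|\mu_i|^B\big\|\to0$, where the norm is the total variation.
\end{Le}
\begin{proof}
Fix~$i$. Take~$\mu=\mu_i$ and a set~$F$ with~$|\mu|(F)>0$ and~$\dH F<\kappa+1/i$. Shrinking~$F$, we may assume that its diameter is at most one and that~$d\mu/d|\mu|$ is within~$1/i$ of a unit vector~$a_i$ on~$F$. Let~$n$ run through the set~$\mathcal{N}$ of integer parts of the powers of~$1+1/i$.

The levels with~$k\geq n/i$ on all the paths with~$n\in\mathcal{N}$ split into finitely many sequences that are non-decreasing in both coordinates. Along each of them, apply the martingale convergence theorem to the function~$|d\mu/d|\mu|-a_i|$. After shrinking~$F$ once more, we obtain the following. For all large~$n\in\mathcal{N}$, every point of~$F$, and every such level, the box~$B$ containing the point satisfies~$\|\mu^B-a_i|\mu|^B\|\leq2/i$ on average over the shift.

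Cover~$F$ by very small balls whose radii satisfy~$\sum r^{\kappa+1/i}\leq1$. Group the balls according to the largest~$n\in\mathcal{N}$ with~$r\leq2^{-n}$. For some large~$n=n_i$, the corresponding group covers a set~$F'\subset F$ with~$|\mu|(F')\geq n^{-2}$. This group contains at most~$2^{(\kappa+O(1/i))n}$ balls. Let~$\sigma_i$ be the normalized restriction of~$|\mu|$ to~$F'$. The levels with~$k<n/i$ form a proportion~$O(1/i)$ of each path. It remains to pass to a subsequence along which~$a_i$ converges.
\end{proof}

We omit the index~$i$ and pass to a subsequence along which the random measures below converge in law. The position of the random point within its box is uniformly distributed. Hence the limits almost surely do not charge the boundaries of dyadic cubes.

We use the following \emph{comparison principle}. Let~$\tau=\tau_i$ be probability measures such that the relative entropy of~$\sigma$ with respect to~$\tau$ on the boxes of level~$(n,n)$, averaged over the shift, is~$o(n)$. Fix~$L$. By the chain rule, the mean relative entropy of~$\sigma^B$ with respect to~$\tau^B$, computed on the boxes that lie~$L$ steps further along the path, tends to zero. By Pinsker's inequality,~$\sigma^B-\tau^B\to0$ weakly in probability on the paths~$(k,\rho k)$. The same holds for the~$x$-marginals on the path~$(k,n)$ and for the~$y$-marginals on the path~$(n,k)$.

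First apply this principle to~$\tau=|\mu|$, for which the relative entropy is at most~$2\log n$. For each~$j$ choose~$J\not\ni j$ such that~$(b_j,b_j')=(a_J,a_{J\cup\{j\}})\ne0$. We rescale~\eqref{Constraint} and pass to the limit using Lemma~\ref{Localization}. This gives
\begin{equation}\label{Limit}
\big(b_jQ_j-b_j'(P_j-1)\big)(D)\nu=0
\end{equation}
in the open unit cube or square, almost surely. For a mixed pair,~$\nu$ is the limit of~$\sigma^B$ on the path~$(k,\rho k)$. For the first pure pair,~$\nu$ is the limit~$\alpha$ of the~$x$-marginal of~$\sigma^B$ on the path~$(k,n)$. For the second, it is the limit~$\beta$ of the~$y$-marginal on the path~$(n,k)$.

Thus~$\alpha$ is annihilated by a non-zero homogeneous operator. Choose a direction in which its symbol does not vanish. By microlocal elliptic regularity (Theorem~8.3.1 in~\cite{Hormander}), the Fourier transform of any smooth cutoff of~$\alpha$ decays rapidly along the line with this direction. So the projection of~$\alpha$ onto the line is absolutely continuous, and~$\dH\alpha\geq1$. Let~$H_L(\alpha)$ be the binary entropy of~$\alpha$ on the dyadic squares of side~$2^{-L}$. It follows that
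\begin{equation*}
h(\alpha):=\liminf_{L\to\infty}H_L(\alpha)/L\geq1\qquad\hbox{almost surely.}
\end{equation*}

Let~$X_k$ and~$Y_k$ be the squares of side~$2^{-k}$ that contain the two components of the random point. All their entropies are conditional on the shift. For each fixed~$L$, the chain rule gives
\begin{equation*}
\frac{H(X_n\mid Y_n)}{n}=\frac{1}{nL}\sum_{k<n}H(X_{k+L}\mid X_k,Y_n)+o(1)\longrightarrow\frac{\E H_L(\alpha)}{L}.
\end{equation*}
By Fatou's lemma, this limit is at least~$\E h(\alpha)\geq1$. The same holds with~$X$ and~$Y$ interchanged. On the other hand,
\begin{equation*}
H(X_n\mid Y_n)+H(Y_n\mid X_n)+I(X_n;Y_n)=H(X_n,Y_n)\leq(\kappa+o(1))n,
\end{equation*}
where~$I$ is the mutual information. We conclude that~$\kappa=2$, that~$I(X_n;Y_n)=o(n)$, and that~$h(\alpha)=h(\beta)=1$ almost surely. In particular, neither~$\alpha$ nor~$\beta$ is absolutely continuous.

Let~$\alpha_k$ and~$\beta_k$ be the two marginals of~$\sigma$, restricted to~$X_k$ and~$Y_k$, normalized, and rescaled. Since~$I(X_n;Y_n)=o(n)$, the comparison principle applies to the product~$\tau$ of the marginals. For it,~$\tau^B=\alpha_k\otimes\beta_l$ at the level~$(k,l)$. Hence, for a uniformly distributed~$k$, the measures~$\alpha_k$ and~$\beta_k$ converge in law to~$\alpha$ and~$\beta$, and the limit of~$\alpha_k\otimes\beta_{\rho k}$ satisfies~\eqref{Limit} for all the mixed pairs with this~$\rho$.

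Fix~$M$ and choose~$k$ uniformly in~$[0,6^{-M}n]$. Let~$(\alpha^{u,v},\beta^{u,v})_{0\leq u,v\leq M}$ be a joint limit in law of the measures~$(\alpha_{2^u3^vk},\beta_{2^u3^vk})$. The law of each index~$2^u3^vk$ has bounded density with respect to the uniform one. So all the almost sure properties established above persist, and we fix a realization that has them.

The polynomials~$p_c$ have no common zero except the origin. If all the operators~$p_c(D)$ annihilated~$\alpha^{u,v}$ in the open square, this measure would be smooth there. So we may assign to it a color~$c$ with~$p_c(D)\alpha^{u,v}\ne0$. We color the measures~$\beta^{u,v}$ in the same way.

Let~$\alpha'=\alpha^{u,v}$, and let~$\beta'$ be~$\beta^{u,v}$,~$\beta^{u+1,v}$, or~$\beta^{u,v+1}$ for~$\rho=1,2,3$, respectively. Suppose that their colors~$(c,c')$ are~$\rho$-forbidden. Consider the corresponding equation~\eqref{Limit} for~$\alpha'\otimes\beta'$. If~$b_j'=0$, it says that~$p_c(D)\alpha'\otimes p_{c'}(D)\beta'=0$, which contradicts the choice of the colors. If~$b_j'\ne0$, test it against a function of~$y$ whose integral with respect to~$\beta'$ equals one. We obtain an elliptic equation for~$\alpha'$, with principal symbol~$-b_j'|\xi|^{m_\rho}$. Then~$\alpha'$ is smooth, which is again a contradiction.

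Therefore,~$\alpha^{u,v}$ and~$\beta^{u,v}$ have the same color, and these colors tile a square of side~$M$. Since~$M$ is arbitrary, a tiling of the plane exists by compactness.

\subsection{From tilings to measures}
Now suppose that a tiling exists, and fix a small~$\eps>0$. We construct~$\mu\in\BV(R)$ with~$\dH\mu\leq2+4\eps$.

Apply Rokhlin's lemma to the rotation by~$\log_23$ of the circle~$\R/\Z$. It provides a set~$\Omega\subset[1,2)$ and a number~$M$ such that the sets~$2^u3^v\Omega$, where~$u\in\Z$ and~$0\leq v\leq M$, are disjoint, and those with~$v<M$ cover more than~$1-\eps$ of the interval~$(0,1)$. For~$v<M$, give the set~$2^u3^v\Omega$ the color of the cell~$(u,v)$. Then the colors of~$t$ and~$\rho t$ are never~$\rho$-forbidden. Pass to compact subsets of the color classes in~$(0,1)$, and then to small neighborhoods of these subsets. We obtain finitely many disjoint closed colored intervals in~$(0,1)$, with rational endpoints and total length greater than~$1-\eps$, such that
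\begin{equation}\label{Separation}
\rho I\cap I'=\varnothing\quad\hbox{whenever the colors of }I\hbox{ and }I'\hbox{ are }\rho\hbox{-forbidden.}
\end{equation}

Take a rapidly increasing sequence~$n_1,n_2,\ldots$ of large multiples of all the denominators. The dilates of our intervals by~$n_h$ form the \emph{generation~$h$}. Let~$\mathcal{I}$ be the union of all the generations. The distance between two intervals of~$\mathcal{I}$ is at least a fixed multiple of their largest endpoint. By~\eqref{Separation}, so is~$\dist(\rho I,I')$ when the colors are~$\rho$-forbidden.

For an interval~$I=[k,k']\in\mathcal{I}$ of color~$c$, put~$e_I=2^k(1,c)$ and~$M_I=2^{k'-k}$. Let~$\Phi_M(t)=\sum_{|q|<M}(1-|q|/M)e^{iqt}$ be the Fej\'er kernel. Let~$g>0$ be a Schwartz function on~$\R^2$ with integral one and spectrum in the unit disc. Consider the Riesz product
\begin{equation*}
\sigma=g(x)\prod_{I\in\mathcal{I}}\Phi_{M_I}(e_I\cdot x)\,dx.
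\end{equation*}
The frequencies~$\sum_Iq_Ie_I$ with~$|q_I|<M_I$ are at mutual distances greater than two. So the partial products are probability measures whose Fourier transforms stabilize on compact sets, and~$\sigma$ is a well-defined probability measure.

Let~$\sigma=\sum_{l\geq0}\sigma_l$ be its smooth Littlewood--Paley decomposition; then~$\|\sigma_l\|_1\lesssim1$. For large~$l$, the piece~$\sigma_l$ vanishes unless~$l$ is within~$O(1)$ of an interval of~$\mathcal{I}$. In that case, we give~$l$ the color~$c$ of this interval. Because of the gaps between the intervals, the spectrum of~$\sigma_l$ lies within~$O(2^{(1-\gamma)l})$ of the line~$\ell_c=0$, for some fixed~$\gamma>0$. By Bernstein's inequality,
\begin{equation}\label{Gain}
\|p(D)^2\sigma_l\|_1\lesssim2^{(2m-\gamma)l},\qquad\|p_{c'}(D)\sigma_l\|_1\lesssim2^{(m-1-\gamma)l}\quad\hbox{for }c'\ne c.
\end{equation}

Put~$u=R_\varnothing(D)^{-1}(\sigma\otimes\sigma)$. Then
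\begin{equation*}
\mu_J=R_J(D)u=\prod_{j\in J}\frac{Q_j}{P_j}(D)\,(\sigma\otimes\sigma).
\end{equation*}
We check that these distributions are finite measures. If~$J$ contains only pure pairs, then by~\eqref{Gain} the distribution~$\mu_J$ is a tensor product of two factors, each of which is~$\sigma$ or a summable function. Suppose that~$J$ contains a mixed pair~$j$, with parameters~$\rho,c,c'$. Each of the multipliers~$Q_i/P_i$ acts on~$L_1$ functions with spectrum in the~$(l,l')$-th dyadic block with a norm bounded uniformly in~$l,l'$, as one sees by rescaling the block to unit size. The same rescaling gives
\begin{equation*}
\Big\|\frac{Q_j}{P_j}(D)(\sigma_l\otimes\sigma_{l'})\Big\|_1\lesssim2^{-m_\rho\max(l,l'/\rho)}\|p_c(D)\sigma_l\|_1\|p_{c'}(D)\sigma_{l'}\|_1\lesssim2^{-|l-l'/\rho|}.
\end{equation*}
This is summable over the region~$|l-l'/\rho|\geq\gamma'l$ for any~$\gamma'>0$. If~$\gamma'$ is small and~$l$ is large, then outside this region the colors of~$l$ and~$l'$ cannot be~$(c,c')$. There~\eqref{Gain} provides an additional factor~$2^{-\gamma\min(l,l')}$. Hence the whole series converges,~$\mu_J\in L_1$, and~$\mu\in\BV(R)$.

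It remains to bound the dimension of~$\mu_\varnothing=\sigma\otimes\sigma$. Put~$M_I'=\lceil M_I^{1-\eps}\rceil$ and~$\Psi_I(x)=\Phi_{M_I'}(e_I\cdot x)/M_I'$. Then~$0\leq\Psi_I\leq1$ and
\begin{equation*}
\int\Psi_I\,d\sigma=\frac{1}{M_I'}\sum_{|q|<M_I'}\Big(1-\frac{|q|}{M_I'}\Big)\Big(1-\frac{|q|}{M_I}\Big)\geq1-\frac{M_I'}{M_I}.
\end{equation*}
Let~$F_h$ be the set where~$\Psi_I\geq\frac12$ for all~$I$ in the generation~$h$. Then~$\sum_h\sigma(\R^2\setminus F_h)<\infty$. For large~$h$, we have~$\Psi_I\geq\frac14$ on the~$2^{-n_h}$-neighborhood of~$F_h$, because~$|\nabla\Psi_I|\lesssim2^{k'}$. With the products taken over this generation,
\begin{equation*}
\int g\prod_I\Psi_I=\prod_I\frac{1}{M_I'}\leq2^{-(1-\eps)^2n_h}.
\end{equation*}
Therefore, the part of~$F_h$ in any fixed disc is covered by~$O(2^{(1+2\eps)n_h})$ discs of radius~$2^{-n_h}$. By the Borel--Cantelli lemma,~$\sigma\otimes\sigma$ is carried by the set~$\liminf_hF_h\times F_h$, whose Hausdorff dimension is at most~$2+4\eps$. Thus~$\kappa(R)\leq2$. Together with the previous subsection, this proves Theorem~\ref{Dimension}.

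\section{Comparison with the homogeneous theory}
In Theorem~\ref{Dimension} we have~$R_\varnothing\geq1$. So~$\BV(R)$ consists of the finite measures whose Fourier transform at each frequency lies in a prescribed line, and this line depends smoothly on the frequency. It is a space of the type introduced in~\cite{ASW}, with dilation invariance omitted. The leading part of each mixed pair is homogeneous with respect to one of three dilation groups, and the tiling problem arises from the interaction of these groups. The theorem does not conflict with the conjecture in~\cite{ADHR}, which gives a lower bound in terms of the principal symbol.

Two limitations of Theorem~\ref{Main} should be stated. First, the number of variables is a part of the input, and we do not know whether it can be fixed. Second, the proof does not cover the inequalities with an~$L_q$ norm,~$q>1$, on the left. The passage from~\eqref{Vector} to~\eqref{Scalar} uses that both sides have the same exponent, so that concentration in the auxiliary planes does not affect their ratio.

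\end{document}
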